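\documentclass{amsart}
\usepackage{amssymb,latexsym,mathtools,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\cov}{\mathsf{cov}}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\stem}{\mathrm{stem}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\id}{\mathcal{I}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\up}{^{\uparrow}}
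\newenvironment{proofclaim}[1][Proof of the claim]{\noindent\textbf{#1.} }{\hfill \rule{0.5em}{0.5em}\medskip}

\title[Laver Forcing with Normed Co-ideals and Michael's Problem]{Laver Forcing Associated with Normed Co-ideals, and a Model with no Michael Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A Michael space is a regular Lindel\"of space whose product with the irrationals is not Lindel\"of. Michael's problem asks whether such a space can be constructed in $\ZFC$. We show that it cannot: it is consistent that the product of every Lindel\"of space with the irrationals is Lindel\"of. The model is obtained by iterating two variants of Laver forcing, whose successor sets are taken from co-ideals arising from the theorems of Galvin--Prikry and of Gowers. Both have the Laver property, by a slalom criterion adapted from work of Guzm\'an, Nieto-de la Rosa and Ramos-Garc\'ia. As an application, it is independent of $\ZFC$ whether every productively Lindel\"of metrizable space is $\sigma$-compact, and whether every productively Lindel\"of space is Menger.
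\end{abstract}

\maketitle

\section{Introduction.}

The product of a Lindel\"of space and a $\sigma$-compact space is always Lindel\"of. The basic example of a Polish space that is not $\sigma$-compact is the space $\omega^\omega$ of irrationals, and a \emph{Michael space} is a regular Lindel\"of space $X$ such that $X\times\omega^\omega$ is not Lindel\"of. Michael built one from the Continuum Hypothesis (\cite{michael63}, \cite{michael71}). The question of whether there is one in $\ZFC$ is known as \emph{Michael's problem}. A related notion is that of a \emph{productively Lindel\"of} space, that is, a space whose product with every Lindel\"of space is Lindel\"of.

Michael's hypothesis has been weakened several times. As usual, $\mathfrak b$, $\mathfrak d$ and $\mathfrak g$ are the bounding, dominating and groupwise density numbers, and $\cov(\mathcal M)$ is the covering number of the meager ideal (see \cite{blass}). There is a Michael space if $\mathfrak b=\omega_1$ (see \cite{lawrence}), and Alster obtained one from Martin's Axiom in \cite{alster90}. The latter result was improved as follows.

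\begin{theorem}[Moore \cite{moore}]\label{moore}
If $\mathfrak d=\cov(\mathcal M)$, then there is a Michael space.
\end{theorem}

More recently, Mart\'inez-Celis and \.Zuchowski \cite{MZ} gave constructions from special ultrafilters. The existence of a Michael space also has consequences for all productively Lindel\"of spaces.

\begin{theorem}[Repov\v{s} and Zdomskyy \cite{RZ}]\label{RZ}
If there is a Michael space, then every regular productively Lindel\"of space is Menger.
\end{theorem}

To our knowledge, no model without Michael spaces was known. By the results above, such a model must satisfy $\omega_1<\mathfrak b$ and $\cov(\mathcal M)<\mathfrak d$. This suggests adding dominating reals with forcings that have the Laver property (Definition \ref{LP}), since that property is preserved by countable support iterations and rules out Cohen reals.

A flexible source of such forcings is $\mathbb L(\id^+)$, the set of Laver trees whose successor sets are positive for an ideal $\id$. For an increasing $f$ with $f(n)\geq n^2$, let $\mathcal L_f$ be the ideal on the finite sequences bounded by $f$ that is generated by the sets of sequences running through a slalom of width $n+1$. Write $\leq_K$ for the Kat\v{e}tov order. The next result is Theorem 3.5 of \cite{GNR}; for ultrafilters, a characterization was found independently in \cite{HO}.

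\begin{theorem}[Guzm\'an, Nieto-de la Rosa and Ramos-Garc\'ia \cite{GNR}]\label{GNR}
The forcing $\mathbb L(\id^+)$ has the Laver property if and only if $\mathcal L_f\not\leq_K\id\upharpoonright X$ for every such $f$ and every $X\in\id^+$.
\end{theorem}

The idea behind this theorem is that the Laver property can be checked one node at a time. It is enough that every bounded function on a successor set be caught in a slalom after passing to a positive subset. This leaves much freedom in the choice of the co-ideals, and we use that freedom to solve Michael's problem.

\begin{theorem}\label{main}
If $\ZFC$ is consistent, then so is $\ZFC$ together with the statement that $X\times\omega^\omega$ is Lindel\"of for every Lindel\"of space $X$. In particular, it is consistent that there are no Michael spaces.
\end{theorem}

\textbf{Convention:} No separation axioms are assumed unless they are mentioned. A $\sigma$-compact set added by a forcing is identified with its definition, so it is reinterpreted in every larger model.

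The paper is organized as follows.

In Section 2 we adapt the proof of Theorem \ref{GNR} to Laver trees in which each node carries a finite hierarchy of co-ideals.

In Sections 3 and 4 we define two forcings of this kind, each adding a $\sigma$-compact set. The first set contains all the ground model reals, although each of its elements is almost bounded over the ground model. The second set meets every rich family of the ground model, although each of its elements is bounded over the ground model. These terms are defined below.

In Section 5 we prove Theorem \ref{main}. Given a cover of $X\times\omega^\omega$ with no countable subcover, the first forcing produces rich families of reals that witness this failure, and the second one turns those families into a contradiction. Section 6 contains the applications to productively Lindel\"of spaces.

We work with $[\omega]^\omega\subseteq 2^\omega$, which is homeomorphic to $\omega^\omega$. By a \emph{partition} we mean a partition $P=\langle P_n:n<\omega\rangle$ of $\omega$ into consecutive nonempty finite intervals. ``Almost all'' means all but finitely many. We put
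\[
K_P=\{A\subseteq\omega: A\cap P_n\neq\emptyset\text{ for almost all }n\},\qquad A/P=\{n:A\cap P_n\neq\emptyset\}.
\]

\begin{definition}
Let $V$ be an inner model and $A\in[\omega]^\omega$.
\begin{enumerate}
\item $A$ is \emph{bounded over} $V$ if $A\in K_P$ for some partition $P\in V$.
\item $A$ is \emph{almost bounded over} $V$ if there is a partition $P\in V$ such that, for every partition $R\in V$, the set $A/P$ contains infinitely many intervals of $R$.
\item A family $\mathcal G\subseteq[\omega]^\omega$ is \emph{rich} if for every partition $R$, some member of $\mathcal G$ contains infinitely many intervals of $R$.
\end{enumerate}
\end{definition}

Richness is the largeness clause in the definition of a groupwise dense family (see \cite{blass}).

For a tree $T$ of finite sequences and $\tau\in T$, we write $\suc_T(\tau)=\{x:\tau^\frown x\in T\}$, and $T_\tau$ is the tree of nodes of $T$ comparable with $\tau$. A \emph{front} of $T$ is an antichain that meets every infinite branch. The following facts are immediate from the definitions and the tube lemma.

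\begin{proposition}[Folklore]\label{folk}
Let $P$ be a partition and $V$ an inner model.
\begin{enumerate}
\item $K_P$ is $\sigma$-compact. If $F\subseteq[\omega]^\omega$ is $\sigma$-compact, then so is $\{A:A/P\in F\}$.
\item If $g\in V$ and $A$ meets $[n,g(n)]$ for almost all $n$, then $A$ is bounded over $V$.
\item If $P\in V$ and $A/P$ is bounded over $V$, then so is $A$.
\item If $X$ is Lindel\"of and $F$ is $\sigma$-compact, then $X\times F$ is Lindel\"of.
\end{enumerate}
\end{proposition}

\section{When does a normed Laver forcing have the Laver property?}

In this section we set up the class of forcings used in the rest of the paper. We first isolate the property of a co-ideal on which the proof of Theorem \ref{GNR} rests. We then add norms, so that a stronger condition may give up part of the branching at every node.

A \emph{width} is a function $w:\omega\to\omega\setminus\{0\}$ that tends to infinity. A \emph{$w$-slalom} is a function $Z$ on $\omega$ with $|Z(m)|\leq w(m)$ for all $m$. A set $Y$ of functions on $\omega$ is \emph{$w$-narrow} if $|\{f(m):f\in Y\}|\leq w(m)$ for all $m$.

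\begin{definition}\label{LP}
A forcing has the \emph{Laver property} if for every width $w$ and every $g\in\omega^\omega$ in the ground model, and every $f\leq g$ in a generic extension, there is a $w$-slalom $Z$ in the ground model with $f(m)\in Z(m)$ for all $m$.
\end{definition}

\begin{definition}\label{slalomco}
A \emph{slalom co-ideal} on a countable set $D$ is a nonempty, upward closed family $\C$ of infinite subsets of $D$ with the following property. For every $X\in\C$, every width $w$ and every function $\varphi$ from $X$ into a product $\prod_{m<\omega}F_m$ of finite sets, there is $Y\subseteq X$ such that $Y\in\C$ and $\varphi[Y]$ is $w$-narrow.
\end{definition}

Taking $w(0)=1$, we see that whenever a member of $\C$ is split into finitely many pieces, one of the pieces is in $\C$. So $\C$ is indeed a co-ideal.

In both definitions it is enough to check a single width $w_0$ with $w_0(0)=1$. Indeed, given $w$, choose $0=m_0<m_1<\cdots$ such that $w(m)\geq w_0(i)$ for $m\geq m_i$, and treat $f\upharpoonright[m_i,m_{i+1})$ as the $i$-th coordinate of $f$.

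\begin{lemma}\label{closure}
The class of slalom co-ideals is closed under restrictions to members, finite unions of co-ideals on the same set, and Fubini products
\[
\C\otimes\C'=\{X\subseteq D\times D':\{x:X_x\in\C'\}\in\C\},\quad\text{where }X_x=\{y:(x,y)\in X\}.
\]
\end{lemma}
\begin{proof}
Only products need an argument. Let $X\in\C\otimes\C'$, $\varphi$ and $w$ be given. Put $v=\lfloor\sqrt w\rfloor$ and $E=\{x:X_x\in\C'\}$. For $x\in E$, choose $Y_x\subseteq X_x$ in $\C'$ such that
\[
Z_x(m)=\{\varphi(x,y)(m):y\in Y_x\}
\]
defines a $v$-slalom. The map $x\mapsto Z_x$ takes values in a product of finite sets, so it has $v$-narrow image on some $E'\subseteq E$ in $\C$. The set $\{(x,y):x\in E',\ y\in Y_x\}$ is as required.
\end{proof}

\begin{definition}
A \emph{scheme} is a countable tree $\T$ of finite sequences together with, for each $\tau\in\T$, slalom co-ideals $\C^0_\tau\supseteq\C^1_\tau\supseteq\dots\supseteq\C^{|\tau|}_\tau$ on $\suc_{\T}(\tau)$.

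A tree $T\subseteq\T$ \emph{branches above} $s\in T$ if $T=T_s$ and $\suc_T(\tau)\in\C^0_\tau$ for every $\tau\in T$ that extends $s$. In this case we write $s=\stem(T)$ and $T\up=\{\tau\in T:s\subseteq\tau\}$. For $\tau\in T\up$:
\begin{enumerate}
\item the \emph{norm} $\|\tau\|_T$ is the largest $n\leq|\tau|$ such that $\suc_T(\tau)\in\C^n_\tau$;
\item $\tau$ is \emph{$n$-high in} $T$ if $\|\rho\|_T\geq n$ for every $\rho\in T$ that extends $\tau$.
\end{enumerate}
The \emph{normed Laver forcing} $\mathbb L(\T)$ consists of the trees $T$ that branch above some node and are such that, for every $n$, every branch of $T$ passes through an $n$-high node. The order is inclusion.
\end{definition}

The tree $\T$ is a condition, and $|\mathbb L(\T)|\leq\mathfrak c$. The stems of the trees in a generic filter form a branch $r_{gen}$, which runs through every tree in the filter. We will often use the following remark: if $T$ is a condition, $S\subseteq T$ branches above some node, and $\|\tau\|_S\geq\|\tau\|_T-1$ for all $\tau\in S\up$, then $S$ is a condition. We write $S\leq_0T$ if $S\leq T$, the stems agree, and $\|\tau\|_S=\|\tau\|_T$ for all $\tau\in S\up$.

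\begin{theorem}\label{laver}
For every scheme $\T$, the forcing $\mathbb L(\T)$ is proper and has the Laver property.
\end{theorem}

We prepare the proof with three lemmas. They are standard arguments for tree forcings with norms (see \cite{RS}). A condition $T$ \emph{reaches} a set $E$ of conditions if every branch of $T$ passes through a node $\tau\in T\up$ with $T_\tau\in E$. If $E$ is open, this is inherited by stronger conditions.

\begin{lemma}\label{one}
Let $E$ be open and dense, and let $T$ be a condition whose stem is $n$-high. There is $S\leq T$ with the same stem such that $S$ reaches $E$ and the stem is $n$-high in $S$.
\end{lemma}
\begin{proof}
Call $\tau\in T\up$ \emph{good} if the lemma holds for $T_\tau$, and \emph{bad} otherwise. If the set of $x$ such that $\tau^\frown x$ is good belongs to $\C_\tau^{\|\tau\|_T}$, then the union of the corresponding witnesses shows that $\tau$ is good. Hence, if $\tau$ is bad, the set of $x$ such that $\tau^\frown x$ is bad belongs to $\C_\tau^{\|\tau\|_T}$.

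Suppose that the stem is bad. Then there is $R\leq_0T$ such that every node of $R\up$ is bad. Take $R'\leq R$ in $E$ and a node $\tau$ that is $n$-high in $R'$. The condition $R'_\tau$ shows that $\tau$ is good, a contradiction.
\end{proof}

\begin{lemma}\label{fusion}
Given a condition $T$ and open dense sets $E_n$ for $n<\omega$, there is $S\leq T$ that reaches every $E_n$. Moreover, $\mathbb L(\T)$ is proper.
\end{lemma}
\begin{proof}
We construct conditions $T^n$, and fronts $\Phi_n$ of $T^n$ made of $n$-high nodes. Start with $T^0=T$ and $\Phi_0=\{\stem(T)\}$. To get $T^{n+1}$, replace each $T^n_\tau$, for $\tau\in\Phi_n$, by the condition that Lemma \ref{one} gives for $E_n$ and $n$. Let $\Phi_{n+1}$ be the set of minimal nodes $\rho\in T^{n+1}$ such that:
\begin{enumerate}
\item $\rho$ properly extends a node of $\Phi_n$,
\item $\rho$ is $(n+1)$-high in $T^{n+1}$, and
\item $T^{n+1}_\rho\in E_n$.
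\end{enumerate}
Along any branch of $T^{n+1}$, these requirements hold from some point on. So $\Phi_{n+1}$ is a front.

Let $S=\bigcap_nT^n$. It contains every $\Phi_n$. Suppose that $\rho\in S$ extends the stem, and let $m$ be the largest number such that $\rho$ extends a node of $\Phi_m$. Then $\rho$ is a proper initial segment of a node of $\Phi_{m+1}$. Therefore $\suc_S(\rho)=\suc_{T^{m+1}}(\rho)$ and $\|\rho\|_S\geq m$. It follows that the nodes of $\Phi_n$ are $n$-high in $S$. Thus $S$ is a condition, and it reaches each $E_n$ by (3).

For properness, let $N$ be a countable elementary submodel of a large $H(\theta)$ that contains the scheme and $T$. Let the $E_n$ list the open dense sets in $N$. Each $T^n$ can be chosen in $N$. Then $\{T^{n+1}_\rho:\rho\in\Phi_{n+1}\}$ is a subset of $E_n\cap N$ that is predense below $S$, so $S$ is $N$-generic.
\end{proof}

\begin{lemma}[pure decision]\label{pure}
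Let $T$ be a condition. For each $\tau\in\T$, let $\dot x_\tau$ be a name that $T$ forces to lie in a given finite set of the ground model. There is $S\leq T$ such that $S_\tau$ decides $\dot x_\tau$ for every $\tau\in S\up$.
\end{lemma}
\begin{proof}
By Lemma \ref{fusion}, we may assume that for each $\tau$ the condition $T$ reaches the set of conditions deciding $\dot x_\tau$.

\begin{claim}
If $R\leq T$ and $\dot x$ is one of these names, some $R'\leq_0R$ decides $\dot x$.
\end{claim}
\begin{proofclaim}
The nodes $\rho\in R\up$ such that $R_\rho$ does not decide $\dot x$ form a well-founded tree. By induction on this tree we prove the claim for each $R_\rho$. Suppose that for every $y\in\suc_R(\rho)$ we have $R^y\leq_0R_{\rho^\frown y}$ deciding $\dot x$. There are finitely many possible values, so one of them is decided for all $y$ in some set $Y\in\C_\rho^{\|\rho\|_R}$. Then $\bigcup_{y\in Y}R^y\leq_0R_\rho$ decides $\dot x$.
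\end{proofclaim}

Apply the claim at the stem, then at each remaining node of the next level, and so on. The successor set of a given node changes only finitely many times, and its norm never changes. So the intersection $S$ of the resulting trees satisfies $S\leq_0T$ and is as required.
\end{proof}

The next argument is the one used for Theorem \ref{GNR} in \cite{GNR}.

\begin{proof}[Proof of Theorem \ref{laver}]
Properness is part of Lemma \ref{fusion}. Suppose that $T\Vdash``\dot f\leq g"$. Fix an injection $e:\T\to\omega$ that is increasing along branches. By Lemma \ref{pure}, we may assume that $T_\tau$ decides $\dot f\upharpoonright e(\tau)$ for every $\tau\in T\up$. Let $f_\tau\leq g$ be the decided sequence followed by zeros.

For $\tau\in T\up$, apply Definition \ref{slalomco} to the map $x\mapsto f_{\tau^\frown x}$. We get $X_\tau\subseteq\suc_T(\tau)$ in $\C_\tau^{\|\tau\|_T}$ and an $(m+1)$-slalom $Z_\tau$ such that $f_{\tau^\frown x}(m)\in Z_\tau(m)$ for all $x\in X_\tau$ and all $m$. Let $S\leq_0T$ have successor sets $X_\tau$, and let $s$ be its stem. Define
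\[
Z(m)=\begin{cases}\{f_s(m)\}&\text{if }m<e(s),\\ \bigcup\{Z_\tau(m):\tau\in S\up,\ e(\tau)\leq m\}&\text{otherwise.}\end{cases}
\]
Then $Z$ is an $(m+1)^2$-slalom.

We check that $S$ forces $\dot f(m)\in Z(m)$. This is clear for $m<e(s)$. For $m\geq e(s)$, let $\tau$ be the last node on the generic branch with $e(\tau)\leq m$, and let $\tau^\frown x$ be the next one. Since $m<e(\tau^\frown x)$, the value of $\dot f(m)$ is $f_{\tau^\frown x}(m)$, which is in $Z_\tau(m)$.
\end{proof}

In the next two sections, we fix $M_k=(k+2)^k$.

\section{Can the ground model be covered by a $\sigma$-compact set of almost bounded sets?}

In this section we define the first forcing. At level $k$, its generic branch offers $M_k$ finite sets, and a real belongs to the generic $\sigma$-compact set if, at almost every level, it follows one of them. Some of the offers can always be made sparse enough to suit a given old real. On the other hand, any $k+1$ of them can be made dense over long intervals.

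\begin{theorem}\label{A}
There is a proper forcing $\A$ of size $\mathfrak c$ with the Laver property such that, if $G$ is $\A$-generic over $V$, then $V[G]$ has a $\sigma$-compact set $F_{\A}\subseteq[\omega]^\omega$ satisfying:
\begin{enumerate}
\item $[\omega]^\omega\cap V\subseteq F_{\A}$;
\item in every extension of $V[G]$ by a forcing with the Laver property, every element of $F_{\A}$ is almost bounded over $V$.
\end{enumerate}
\end{theorem}

We begin with the co-ideals. Let $D$ be the set of finite subsets of $\omega$ with at least two elements.

\begin{definition}
For $X\subseteq D$:
\begin{enumerate}
\item $X\in\D_0$ if some infinite $B\subseteq\omega$ has infinitely many initial segments in $X$;
\item $X\in\D_1$ if there is an infinite $H\subseteq\omega$ such that every infinite $B\subseteq H$ has infinitely many initial segments in $X$.
\end{enumerate}
\end{definition}

Clearly $\D_1\subseteq\D_0$. We will use the following theorem.

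\begin{theorem}[Galvin and Prikry \cite{GP}]\label{GP}
If $H$ is infinite and $[H]^\omega$ is split into finitely many Borel sets, then there is an infinite $H'\subseteq H$ such that $[H']^\omega$ is contained in one of them.
\end{theorem}

\begin{lemma}\label{D01}
$\D_0$ and $\D_1$ are slalom co-ideals.
\end{lemma}
\begin{proof}
Let $X\subseteq D$ and $\varphi:X\to\prod_mF_m$. Fix enumerations of $D$ and of each $F_m$. Given an infinite $Y\subseteq X$, put $Y_{-1}=Y$. Let $Y_m$ be the subset of $Y_{m-1}$ on which $\varphi(\cdot)(m)$ equals the first value that it takes infinitely often on $Y_{m-1}$. Let $y_m$ be the first element of $Y_m\setminus\{y_i:i<m\}$, and put $Y^*=\{y_m:m<\omega\}$. Then $Y^*$ is an infinite subset of $Y$, the set $\varphi[Y^*]$ is $(m+1)$-narrow, and the map $Y\mapsto Y^*$ is Borel. Applying this to the initial segments of a single set $B$ proves the lemma for $\D_0$.

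Now let $H$ witness $X\in\D_1$. For $B\in[H]^\omega$, let $X(B)$ be the set of initial segments of $B$ that are in $X$, and put
\[
\psi_m(B)=\{\varphi(u)(m):u\in X(B)^*\}.
\]
Each $\psi_m$ is a Borel function with finite range, and $|\psi_m(B)|\leq m+1$. Using Theorem \ref{GP}, choose infinite sets $H\supseteq H_0\supseteq H_1\supseteq\cdots$ with minima $h_0<h_1<\cdots$ such that, for every $v\subseteq\{h_i:i<m\}$, the function $B\mapsto\psi_m(v\cup B)$ is constant on $[H_m]^\omega$.

Let $H'=\{h_i:i<\omega\}$. On $[H']^\omega$, the function $\psi_m$ takes at most $2^m$ values. Hence the set $Y=\bigcup\{X(B)^*:B\in[H']^\omega\}$ has a $(m+1)2^m$-narrow image under $\varphi$, and $H'$ witnesses that $Y\in\D_1$.
\end{proof}

For $J\subseteq M_k$, a \emph{$J$-bush} is a nonempty tree $b\subseteq D^{\leq M_k}$ such that, for every $v\in b$ of length $j<M_k$, the set $\suc_b(v)$ is in $\D_1$ if $j\in J$, and in $\D_0$ otherwise. The subsets of $D^{M_k}$ that contain the top level of a $J$-bush form a Fubini product of copies of $\D_0$ and $\D_1$.

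\begin{definition}
Let $\T_{\A}$ be the tree of all sequences $\langle\bar u^0,\dots,\bar u^{k-1}\rangle$ such that $\bar u^i=\langle u^i_j:j<M_i\rangle\in D^{M_i}$, and $\max u^i_j<\min u^{i'}_{j'}$ whenever $(i,j)$ precedes $(i',j')$ lexicographically. For $\tau$ of length $k$ and $n\leq k$, let $\C^n_\tau$ consist of the subsets of $\suc_{\T_{\A}}(\tau)$ that contain the top level of a $J$-bush for some $J\subseteq M_k$ with $|J|\geq(k+2)^n$. Put $\A=\mathbb L(\T_{\A})$.
\end{definition}

The whole set $\suc_{\T_{\A}}(\tau)$ is the top level of a $J$-bush for every $J$. So Lemmas \ref{closure} and \ref{D01} show that this is a scheme.

We say that $A\subseteq\omega$ \emph{follows} $u\in D$ if $A$ meets $[d,d')$ whenever $d<d'$ are consecutive elements of $u$. If $\langle\bar u^k:k<\omega\rangle$ is the generic branch, we define
\[
F_{\A}=\{A\subseteq\omega:\text{for almost all }k\text{ there is }j<M_k\text{ such that }A\text{ follows }u^k_j\}.
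\]
This is an $F_\sigma$ subset of $2^\omega$ made of infinite sets, so it is a $\sigma$-compact subset of $[\omega]^\omega$. We say that $u$ is \emph{$g$-fine} if $u$ meets $(n,g(n)]$ for every $n\in[\min u,\max u)$.

\begin{lemma}\label{Adense}
The following hold in $V[G]$.
\begin{enumerate}
\item Every infinite $A\subseteq\omega$ in $V$ belongs to $F_{\A}$.
\item If $h\in\omega^\omega\cap V$, then $\max u^k_j>h(\min u^k_j)$ for almost all $k$ and all $j<M_k$.
\item If $Z$ is a $(k+1)$-slalom with $Z(k)\subseteq M_k$, then there is a strictly increasing $g\in V$ with $g(n)>n$ for all $n$, such that $u^k_j$ is $g$-fine for almost all $k$ and all $j\in Z(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are density arguments. Given a condition $T$ and $\tau\in T\up$ of length $k$, fix $J_\tau$ with $|J_\tau|\geq(k+2)^{\|\tau\|_T}$ and a $J_\tau$-bush $b_\tau$ whose top level is contained in $\suc_T(\tau)$. In each case we prune the bushes. We then let $S\subseteq T$ be the tree with the same stem whose successor sets are the top levels of the pruned bushes.

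(1) If $H$ witnesses $X\in\D_1$, take an infinite $H'\subseteq H$ such that $A$ meets $[d,d')$ for all $d<d'$ in $H'$. Then $H'$ witnesses that $\{u\in X:A\text{ follows }u\}\in\D_1$. So we may prune $b_\tau$ at the nodes of length $\min J_\tau$, keeping only the successors that $A$ follows. The result is still a $J_\tau$-bush. Hence $S\leq_0T$, and $S$ forces $A\in F_{\A}$.

(2) Almost all initial segments $u$ of any infinite set satisfy $\max u>h(\min u)$. Discarding the others at every node of $b_\tau$ leaves a $J_\tau$-bush, so $S\leq_0T$ is as required.

(3) Let $\dot Z$ be a name for such a slalom. By Lemma \ref{pure}, we may assume that each $T_\tau$ decides $\dot Z(|\tau|)$, with value $Z_\tau$. Passing to a $1$-high node, we may also assume that all norms are positive.

For each $v\in b_\tau$ with $|v|\in Z_\tau$, choose an infinite set $B_{\tau,v}$ with infinitely many initial segments in $\suc_{b_\tau}(v)$, and keep only those successors. What remains is a $(J_\tau\setminus Z_\tau)$-bush. For $k=|\tau|$ and $n=\|\tau\|_T$ we have
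\[
|J_\tau\setminus Z_\tau|\geq(k+2)^n-(k+1)\geq(k+2)^{n-1}.
\]
So the norms drop by at most one, and $S$ is a condition.

The number $\min B_{\tau,v}$ is larger than every element of the sets that occur in $\tau$ and $v$. Hence, for each $n$, only finitely many pairs $(\tau,v)$ satisfy $\min B_{\tau,v}\leq n$. Choose a strictly increasing $g$ with $g(n)>n$ such that $B_{\tau,v}$ meets $(n,g(n)]$ for all these pairs. Every initial segment of every $B_{\tau,v}$ is $g$-fine, so $S$ forces the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{laver} and Lemma \ref{Adense}(1), only (2) remains. Let $A\in F_{\A}$ lie in an extension of $V[G]$ by a forcing with the Laver property. Choose $j(k)<M_k$ such that $A$ follows $u^k_{j(k)}$ for almost all $k$. There is a $(k+1)$-slalom $Z\in V[G]$ with $j(k)\in Z(k)\subseteq M_k$ for all $k$. Let $g\in V$ be given by Lemma \ref{Adense}(3). Define a partition $P\in V$ by $P_i=[p_i,p_{i+1})$, where $p_0=0$ and $p_{i+1}=g(g(p_i))$.

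Suppose that $A$ follows a $g$-fine set $u$ and that $[p_i,p_{i+1}]\subseteq[\min u,\max u]$. The first element $d$ of $u$ above $p_i$ satisfies $d\leq g(p_i)<\max u$. The next element $d'$ of $u$ satisfies $d'\leq g(d)\leq p_{i+1}$. Since $A$ meets $[d,d')$, we get $i\in A/P$.

Now let $R\in V$ be a partition. Choose $h\in V$ such that each $[n,h(n)]$ contains $[p_{\min R_l},p_{\max R_l+1}]$ for some $l$. By Lemma \ref{Adense}(2), for almost all $k$ the interval $[\min u^k_{j(k)},\max u^k_{j(k)}]$ contains an interval of this form, and then $R_l\subseteq A/P$. Different values of $k$ give different values of $l$. Thus $A/P$ contains infinitely many intervals of $R$.
\end{proof}

\section{Can a $\sigma$-compact set of bounded sets meet every rich family?}

In this section we define the second forcing. Its generic branch cuts $\omega$ into intervals and offers $M_k$ subsets of the $k$-th interval. One offer at each level can be placed inside a suitable member of a given rich family, while any $k+1$ offers can be forced to have small gaps.

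\begin{theorem}\label{B}
There is a proper forcing $\B$ of size $\mathfrak c$ with the Laver property such that, if $G$ is $\B$-generic over $V$, then $V[G]$ has a $\sigma$-compact set $F_{\B}\subseteq[\omega]^\omega$ satisfying:
\begin{enumerate}
\item $F_{\B}\cap\mathcal G\neq\emptyset$ for every $\mathcal G\in V$ that is rich in $V$;
\item in every extension of $V[G]$ by a forcing with the Laver property, every element of $F_{\B}$ is bounded over $V$.
\end{enumerate}
\end{theorem}

The co-ideals now live on the set $M^{<\omega}$ of words in the letters $0,\dots,M-1$.

\begin{definition}
Let $1\leq N\leq M$. An \emph{$N$-frame} is a pair $(C,\pi)$, where $C$ is a partition, whose intervals we call \emph{cells}, and $\pi:\{0,\dots,M\}\to\{0,\dots,N\}$ is a nondecreasing surjection. A word $t\in M^{<\omega}$ \emph{realizes} $\sigma\in N^{<\omega}$ in this frame if
\[
|t|\in C_{|\sigma|}\qquad\text{and}\qquad\pi\bigl(\max\{t(l):l\in C_i\}\bigr)=\sigma(i)\ \text{ for all }i<|\sigma|.
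\]
We say that $(C,\pi)$ is a frame \emph{for} $X\subseteq M^{<\omega}$ if every $\sigma\in N^{<\omega}$ is realized by some member of $X$. Let $\mathcal E^N_M$ be the family of sets $X\subseteq M^{<\omega}$ for which there is an $N$-frame.
\end{definition}

Singleton cells and the identity map show that $M^{<\omega}\in\mathcal E^M_M$.

\begin{lemma}\label{window}
Let $(C,\pi)$ be an $N$-frame for $X$, and let $N'\geq1$ and $r\geq 0$ satisfy $r+N'\leq N$. The set of $t\in X$ that realize a word with all its letters in $[r,r+N')$ belongs to $\mathcal E^{N'}_M$. In particular, $\mathcal E^N_M\subseteq\mathcal E^{N'}_M$.
\end{lemma}
\begin{proof}
Keep the cells and use $\pi'=\min\{\max\{\pi-r,0\},N'\}$. If $\sigma\in(N')^{<\omega}$ and $t$ realizes $\langle\sigma(i)+r:i<|\sigma|\rangle$ in $(C,\pi)$, then $t$ realizes $\sigma$ in $(C,\pi')$.
\end{proof}

To see that these families are slalom co-ideals, we need Gowers' theorem. Let $\FIN_N$ be the set of finitely supported functions $x:\omega\to\{0,\dots,N\}$ that take the value $N$. Put $(\partial x)(i)=\max\{x(i)-1,0\}$. A \emph{block sequence} is a sequence $W=\langle w_n:n<\omega\rangle$ in $\FIN_N$ with $\max\supp(w_n)<\min\supp(w_{n+1})$ for all $n$. Its \emph{span} is
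\[
\langle W\rangle=\Bigl\{\sum_{n}\partial^{N-x(n)}w_n:x\in\FIN_N\Bigr\}.
\]
If $W'$ is a block sequence of elements of $\langle W\rangle$, then $\langle W'\rangle\subseteq\langle W\rangle$.

\begin{theorem}[Gowers \cite{gowers}; see also \cite{todorcevic}]\label{gowers}
For every block sequence $W$ in $\FIN_N$ and every finite coloring of $\langle W\rangle$, there is a block sequence $W'$ of elements of $\langle W\rangle$ such that $\langle W'\rangle$ is monochromatic.
\end{theorem}

The theorem is usually stated for $\langle W\rangle=\FIN_N$. The form above follows through the bijection $x\mapsto\sum_n\partial^{N-x(n)}w_n$, which respects $\partial$ and sums of functions with disjoint supports.

\begin{lemma}\label{EN}
$\mathcal E^N_M$ is a slalom co-ideal.
\end{lemma}
\begin{proof}
Let $(C,\pi)$ be an $N$-frame for $X$, and let $\varphi:X\to\prod_mF_m$. For $x\in\FIN_N$, let $i(x)$ be the first place where $x$ takes the value $N$, and choose $t(x)\in X$ that realizes $x\upharpoonright i(x)$.

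We construct block sequences $W^m$, with first terms $w_m$. Once $w_0,\dots,w_{m-1}$ are known, put
\[
v_\sigma=\sum_{n<m}\partial^{N-\sigma(n)}w_n\qquad\text{for }\sigma\in N^m.
\]
By Theorem \ref{gowers}, we can choose $W^m$ so that:
\begin{enumerate}
\item if $m>0$, the terms of $W^m$ lie in the span of $W^{m-1}$ with its first term removed;
\item for each $\sigma\in N^m$, the function $y\mapsto\varphi(t(v_\sigma+y))(m)$ is constant on $\langle W^m\rangle$.
\end{enumerate}
For $\sigma\in N^{<\omega}$, let $x_\sigma=v_\sigma+w_{|\sigma|}$. Put $Y=\{t(x_\sigma):\sigma\in N^{<\omega}\}$.

If $|\sigma|\geq m$, then $x_\sigma=v_{\sigma\upharpoonright m}+y$ for some $y\in\langle W^m\rangle$. By (2), $\varphi(t(x_\sigma))(m)$ then depends only on $\sigma\upharpoonright m$. So $\varphi[Y]$ has at most $\sum_{i\leq m}N^i\leq(N+1)^m$ values at coordinate $m$.

It remains to find a frame for $Y$. Let $e_{-1}=-1$, $e_n=\max\supp(w_n)$ and
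\[
C'_n=\bigcup\{C_i:e_{n-1}<i\leq e_n\}.
\]
Fix $\sigma\in N^m$. For $n<m$, the maximum of $x_\sigma$ on $(e_{n-1},e_n]$ is $\sigma(n)$, which is less than $N$. Hence $i(x_\sigma)\in(e_{m-1},e_m]$. Since $\pi$ is nondecreasing, it follows that $t(x_\sigma)$ realizes $\sigma$ in $(C',\pi)$. Thus $Y\in\mathcal E^N_M$.
\end{proof}

\begin{definition}
Let $\T_{\B}$ be the tree of all sequences $\langle t_0,\dots,t_{k-1}\rangle$ with $t_i\in M_i^{<\omega}$. For $\tau$ of length $k$ and $n\leq k$, let $\C^n_\tau=\mathcal E^{(k+2)^n}_{M_k}$. Put $\B=\mathbb L(\T_{\B})$.
\end{definition}

By Lemmas \ref{window} and \ref{EN}, this is a scheme. For $\tau=\langle t_0,\dots,t_{k-1}\rangle$, let $a_\tau=\sum_{i<k}(|t_i|+1)$. For $t\in M^{<\omega}$ and $1\leq j\leq M$, define
\[
u_j(t)=\{|t|\}\cup\{l<|t|:t(l)\geq j\ \text{ or }\ t(l')<j\text{ for all }l'<l\}.
\]
So $u_j(t)$ contains $|t|$, every position up to the first letter $\geq j$, and the positions of the later letters $\geq j$.

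Let $r_{gen}=\langle t_k:k<\omega\rangle$ be the generic branch and $a_k=a_{r_{gen}\upharpoonright k}$. The intervals $a_k+[0,|t_k|]$ partition $\omega$. We define
\[
F_{\B}=\{A\subseteq\omega:\text{for almost all }k\text{ there is }j\in[1,M_k]\text{ with }a_k+u_j(t_k)\subseteq A\}.
\]
As before, this is a $\sigma$-compact subset of $[\omega]^\omega$.

Given a condition $T$ and $\tau\in T\up$, put $N_\tau=(|\tau|+2)^{\|\tau\|_T}$ and fix an $N_\tau$-frame $(C^\tau,\pi^\tau)$ for $\suc_T(\tau)$. For each $n$, only finitely many $\tau$ satisfy $a_\tau\leq n$. So there is a strictly increasing function $g_T$, with $g_T(n)>n$ for all $n$, such that
\begin{equation}\label{gT}
\text{if }\tau\in T\up\text{ and }n\in a_\tau+C^\tau_i,\text{ then }a_\tau+C^\tau_{i+1}\subseteq(n,g_T(n)].
\end{equation}

\begin{lemma}\label{commit}
If $\mathcal G$ is rich and $T\in\B$, then there are $A\in\mathcal G$ and $S\leq T$ such that $S\Vdash``A\in F_{\B}"$.
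\end{lemma}
\begin{proof}
We may assume that all norms in $T$ are positive, so that $N_\tau\geq2$ for all $\tau\in T\up$. Let $g=g_T$. By richness, there is $A\in\mathcal G$ that contains $[n,g(g(g(n)))]$ for infinitely many $n$. Call a number $n$ \emph{safe} if $[n,g(n)]\subseteq A$. For $\tau\in T\up$, let $I_\tau$ be the set of $i>0$ such that both $n$ and $n+1$ are safe for every $n\in a_\tau+C^\tau_i$.

The set $I_\tau$ is infinite. Indeed, suppose that $n\in a_\tau+C^\tau_i$ and $[n,g(g(g(n)))]\subseteq A$. Then every number in $[n,g(g(n))]$ is safe, and \eqref{gT} gives $i+1\in I_\tau$.

Notice also that if $t$ realizes, in $(C^\tau,\pi^\tau)$, a word whose length is in $I_\tau$, then $a_{\tau^\frown t}=a_\tau+|t|+1$ is safe. In particular, there is $s\in T\up$ such that $a_s$ is safe.

\begin{claim}
Let $\tau\in T\up$ have length $k$, and assume that $a_\tau$ is safe. There are $X_\tau\subseteq\suc_T(\tau)$ in $\mathcal E^{N_\tau-1}_{M_k}$ and $j\in[1,M_k]$ such that, for all $t\in X_\tau$, the number $a_{\tau^\frown t}$ is safe and $a_\tau+u_j(t)\subseteq A$.
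\end{claim}
\begin{proofclaim}
Write $C$, $\pi$, $N$ for $C^\tau$, $\pi^\tau$, $N_\tau$, and let $i_0<i_1<\cdots$ enumerate $I_\tau$. Given $\sigma\in(N-1)^m$, define $\hat\sigma\in N^{i_m}$ by
\[
\hat\sigma(0)=1,\qquad\hat\sigma(i_l)=\sigma(l)+1\ \text{ for }l<m,\qquad\hat\sigma(i)=0\ \text{ otherwise}.
\]
Choose $t_\sigma\in\suc_T(\tau)$ that realizes $\hat\sigma$, and let $X_\tau$ be the set of all these words. Since $|\hat\sigma|\in I_\tau$, the number $a_{\tau^\frown t_\sigma}$ is safe.

Let $j$ be the least number with $\pi(j)=1$. The word $t_\sigma$ has a letter $\geq j$ in $C_0$, and it has no such letter outside $C_0\cup C_{i_0}\cup\dots\cup C_{i_m}$. Therefore
\[
u_j(t_\sigma)\subseteq C_0\cup C_{i_0}\cup\dots\cup C_{i_m}.
\]
We have $a_\tau+C_0\subseteq A$ by \eqref{gT}, because $a_\tau$ is safe. We have $a_\tau+C_{i_l}\subseteq A$ because $i_l\in I_\tau$. So $a_\tau+u_j(t_\sigma)\subseteq A$.

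Finally, put $i_{-1}=-1$, $C'_l=\bigcup\{C_i:i_{l-1}<i\leq i_l\}$ and $\pi'=\max\{\pi-1,0\}$. Then $t_\sigma$ realizes $\sigma$ in $(C',\pi')$, so this is an $(N-1)$-frame for $X_\tau$.
\end{proofclaim}

Starting from $s$, the claim gives a tree $S\subseteq T$ with stem $s$ and successor sets $X_\tau$. Since $N_\tau-1\geq(|\tau|+2)^{\|\tau\|_T-1}$, the norms drop by at most one. Thus $S$ is a condition, and it forces $A\in F_{\B}$.
\end{proof}

\begin{lemma}\label{freeze}
Let $Z\in V[G]$ be a $(k+1)$-slalom with $Z(k)\subseteq[1,M_k]$. There is $g\in V$ such that for almost all $k$, all $j\in Z(k)$ and all $n\in a_k+[0,|t_k|]$, the set $a_k+u_j(t_k)$ meets $[n,g(n)]$.
\end{lemma}
\begin{proof}
Let $T$ be a condition and $\dot Z$ a name for such a slalom. As in Lemma \ref{Adense}, we may assume that all norms in $T$ are positive and that each $T_\tau$ decides $\dot Z(|\tau|)$, with value $Z_\tau$.

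Fix $\tau\in T\up$ of length $k$, and write $C$, $\pi$ for $C^\tau$, $\pi^\tau$. Let $N'=N_\tau/(k+2)$. The interval $[0,N_\tau)$ splits into $k+2$ intervals of length $N'$, and one of them, say $[r,r+N')$, is disjoint from $\pi[Z_\tau]$. Let $X_\tau$ be the set of $t\in\suc_T(\tau)$ that realize a word with all its letters in $[r,r+N')$. By Lemma \ref{window}, $X_\tau\in\C_\tau^{\|\tau\|_T-1}$.

Let $t\in X_\tau$, with $|t|\in C_m$, and let $j\in Z_\tau$. We show that $u_j(t)$ meets $C_i$ for every $i\leq m$. For $i=m$ this holds because $|t|\in u_j(t)$. For $i<m$ there are two cases.

Case 1: $\pi(j)<r$. The largest letter of $t$ in $C_i$ is sent by $\pi$ to a number $\geq r$, so it is greater than $j$. Its position belongs to $u_j(t)$.

Case 2: $\pi(j)\geq r+N'$. Every letter of $t$ in $C_0\cup\dots\cup C_{m-1}$ is sent by $\pi$ to a number $<r+N'$, so it is less than $j$. Hence $C_i\subseteq u_j(t)$.

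Now let $n\in a_\tau+[0,|t|]$, say $n\in a_\tau+C_i$. If $i<m$, then $a_\tau+u_j(t)$ meets $a_\tau+C_{i+1}$. If $i=m$, it contains the point $a_\tau+|t|$, which is at least $n$ and lies in $a_\tau+C_i$. In both cases, \eqref{gT} shows that $a_\tau+u_j(t)$ meets $[n,g_T(n)]$.

The subtree of $T$ with the same stem and successor sets $X_\tau$ is a condition, and it forces the conclusion with $g=g_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{laver} and Lemma \ref{commit}, only (2) remains. Let $A\in F_{\B}$ lie in an extension of $V[G]$ by a forcing with the Laver property. Choose $j(k)\in[1,M_k]$ such that $a_k+u_{j(k)}(t_k)\subseteq A$ for almost all $k$. There is a $(k+1)$-slalom $Z\in V[G]$ with $j(k)\in Z(k)\subseteq[1,M_k]$ for all $k$. If $g\in V$ is given by Lemma \ref{freeze}, then $A$ meets $[n,g(n)]$ for almost all $n$. So $A$ is bounded over $V$.
\end{proof}

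\section{Using the two forcings to eliminate Michael spaces.}

In this section we prove Theorem \ref{main}. We need the following standard facts about iterations. For (1), (2) and (4) see Chapters III and VI of \cite{shelah} and Chapter 6 of \cite{BJ}. Item (3) is the reflection lemma of Blass and Shelah \cite{BS}.

\begin{theorem}\label{iteration}
Assume $\CH$. Let $\langle\mathbb P_\xi,\dot{\mathbb Q}_\xi:\xi<\omega_2\rangle$ be a countable support iteration of proper forcings of size at most $\mathfrak c$, and let $V_\xi$ denote the extension by $\mathbb P_\xi$.
\begin{enumerate}
\item $\mathbb P_{\omega_2}$ is proper and has the $\omega_2$-chain condition, and $\CH$ holds in $V_\xi$ for every $\xi<\omega_2$.
\item If $\xi\leq\omega_2$ has uncountable cofinality, then every real of $V_\xi$ belongs to $V_\eta$ for some $\eta<\xi$.
\item If $U\in V_{\omega_2}$ is a set of reals, there is a club of $\omega_2$ such that $U\cap V_\xi\in V_\xi$ for every $\xi$ of cofinality $\omega_1$ in that club.
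\item If every iterand has the Laver property, then for each $\xi<\omega_2$ the model $V_{\omega_2}$ is an extension of $V_\xi$ by a forcing with the Laver property.
\end{enumerate}
\end{theorem}

Start with a model of $\mathsf{GCH}$, and fix disjoint stationary subsets $S_{\A}$ and $S_{\B}$ of $\{\xi<\omega_2:\cf(\xi)=\omega_1\}$. Iterate with countable support for $\omega_2$ steps, using $\B$ at the stages in $S_{\B}$ and $\A$ at all other stages. Each iterand is defined in the current model $V_\xi$. Let $F_\xi$ be the $\sigma$-compact set added at stage $\xi$. By the chain condition, $S_{\A}$ and $S_{\B}$ remain stationary. By Theorem \ref{iteration}(4), clause (2) of Theorem \ref{A} or of Theorem \ref{B} applies to $F_\xi$ in the final model, with $V_\xi$ as the ground model.

Theorem \ref{main} follows from the next result. The decreasing sequence in its proof is a version of the Michael sequences introduced by Moore in \cite{moore}.

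\begin{theorem}\label{model}
In $V_{\omega_2}$, the product $X\times[\omega]^\omega$ is Lindel\"of for every Lindel\"of space $X$.
\end{theorem}
\begin{proof}
Work in $V_{\omega_2}$. Suppose that $X$ is Lindel\"of and that $\W$ is an open cover of $X\times[\omega]^\omega$ with no countable subcover. For each partition $P$, use Proposition \ref{folk} to choose a countable $\W_P\subseteq\W$ that covers $X\times K_P$. For $\xi<\omega_2$, define
\[
\W_\xi=\bigcup\{\W_P:P\in V_\xi\},\qquad
U_\xi=\Bigl\{A\in[\omega]^\omega:X\times\{A\}\not\subseteq\bigcup\W_\xi\Bigr\}.
\]
Each $\W_\xi$ has size at most $\omega_1$, and the sets $U_\xi$ decrease. By construction, no element of $U_\xi$ is bounded over $V_\xi$.

\begin{claim}\label{c1}
$U_\xi\neq\emptyset$ for every $\xi<\omega_2$.
\end{claim}
\begin{proofclaim}
Otherwise $\W_\xi=\{O_\alpha:\alpha<\omega_1\}$ is a cover. As there is no countable subcover, for each $\alpha<\omega_1$ we can pick $(x_\alpha,A_\alpha)\notin\bigcup_{\beta<\alpha}O_\beta$. There is $\zeta\in S_{\A}$ such that every $A_\alpha$ is in $V_\zeta$, and hence in $F_\zeta$. Since $X\times F_\zeta$ is Lindel\"of, it is covered by $\{O_\beta:\beta<\alpha\}$ for some $\alpha<\omega_1$. This contradicts the choice of $(x_\alpha,A_\alpha)$.
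\end{proofclaim}

\begin{claim}\label{c2}
Let $\cf(\xi)=\omega_1$ and let $F\subseteq[\omega]^\omega$ be $\sigma$-compact. If $F$ meets $U_\eta$ for every $\eta<\xi$, then $F$ meets $U_\xi$.
\end{claim}
\begin{proofclaim}
If $F\cap U_\xi=\emptyset$, then $\W_\xi$ covers the Lindel\"of space $X\times F$. By Theorem \ref{iteration}(2), $\W_\xi=\bigcup_{\eta<\xi}\W_\eta$. A countable subcover is therefore contained in $\W_\eta$ for some $\eta<\xi$, and then $F\cap U_\eta=\emptyset$.
\end{proofclaim}

We now use the stages at which $\A$ was forced.

\begin{claim}\label{c3}
There are a partition $P$, an unbounded set $S\subseteq\omega_2$ and sets $A_\zeta\in U_\zeta$ for $\zeta\in S$ such that, for every $\zeta\in S$, the set $A_\zeta/P$ contains infinitely many intervals of every partition in $V_\zeta$.
\end{claim}
\begin{proofclaim}
By Claim \ref{c1}, there is a club of $\zeta<\omega_2$ such that $U_\eta\cap V_\zeta\neq\emptyset$ for all $\eta<\zeta$. Let $\zeta\in S_{\A}$ belong to this club. By Theorem \ref{A}(1), $F_\zeta$ meets $U_\eta$ for every $\eta<\zeta$. Claim \ref{c2} gives $A_\zeta\in F_\zeta\cap U_\zeta$. By Theorem \ref{A}(2), $A_\zeta$ is almost bounded over $V_\zeta$. Let $P^\zeta\in V_\zeta$ be a partition that witnesses this.

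Each $P^\zeta$ belongs to $V_\eta$ for some $\eta<\zeta$. By Fodor's lemma, the same $\eta$ works for a stationary set of $\zeta$. Since $V_\eta$ has only $\omega_1$ partitions, $P^\zeta$ is constant on a stationary set $S$.
\end{proofclaim}

Fix $P$, $S$ and the sets $A_\zeta$. Using Theorem \ref{iteration}(3) and a diagonal intersection of clubs, choose $\xi\in S_{\B}$ such that:
\begin{enumerate}[(i)]
\item $P\in V_\xi$ and $S\cap\xi$ is cofinal in $\xi$;
\item $A_\zeta\in V_\xi$ for every $\zeta\in S\cap\xi$;
\item $U_\eta\cap V_\xi\in V_\xi$ for every $\eta<\xi$.
\end{enumerate}
For $\eta<\xi$, the family
\[
\mathcal G_\eta=\{A/P:A\in U_\eta\cap V_\xi\}
\]
belongs to $V_\xi$, and it is rich there. Indeed, if $R\in V_\xi$ is a partition, there is $\zeta\in S\cap[\eta,\xi)$ with $R\in V_\zeta$. Then $A_\zeta\in U_\eta\cap V_\xi$, and $A_\zeta/P$ contains infinitely many intervals of $R$.

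Let $F=\{A:A/P\in F_\xi\}$, which is a $\sigma$-compact subset of $[\omega]^\omega$. By Theorem \ref{B}(1), $F_\xi$ meets every $\mathcal G_\eta$. Hence $F$ meets $U_\eta$ for every $\eta<\xi$, and Claim \ref{c2} gives $A\in F\cap U_\xi$. By Theorem \ref{B}(2), $A/P$ is bounded over $V_\xi$. By Proposition \ref{folk}(3), so is $A$. But no element of $U_\xi$ is bounded over $V_\xi$, a contradiction.
\end{proof}

In this model $\cov(\mathcal M)=\omega_1$, because no Cohen reals are added, and $\mathfrak b=\mathfrak c=\omega_2$, by Theorem \ref{A}(1). This agrees with the restrictions recalled in the introduction.

\section{Some consequences for productively Lindel\"of spaces.}

In this section we record what Theorem \ref{model} says about other factors. A space $Y$ is \emph{$K$-analytic} if $Y=\bigcup_{f\in\omega^\omega}\Psi(f)$ for some upper semicontinuous map $\Psi$ with compact values. Every Polish space, and more generally every continuous image of $\omega^\omega$, is $K$-analytic.

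\begin{coro}
It is consistent that every $K$-analytic space is productively Lindel\"of.
\end{coro}
\begin{proof}
Work in the model of Theorem \ref{model}. Let $X$ be Lindel\"of, let $Y$ and $\Psi$ be as above, and let $\W$ be an open cover of $X\times Y$. By the tube lemma and upper semicontinuity, each $(x,f)\in X\times\omega^\omega$ has an open neighborhood $O\times N$ such that $O\times\bigcup_{f'\in N}\Psi(f')$ is covered by finitely many members of $\W$. Countably many of these neighborhoods cover $X\times\omega^\omega$, so $\W$ has a countable subcover.
\end{proof}

\begin{coro}
Each of the following statements is independent of $\ZFC$:
\begin{enumerate}
\item there is a Michael space;
\item every regular productively Lindel\"of space is Menger;
\item every productively Lindel\"of metrizable space is $\sigma$-compact.
\end{enumerate}
\end{coro}
\begin{proof}
All three hold under $\CH$. For (1) and (3) see \cite{michael71} and \cite{alster88}, and (2) follows from (1) by Theorem \ref{RZ}. In the model of Theorem \ref{model}, the space $\omega^\omega$ is productively Lindel\"of. It is neither Menger nor $\sigma$-compact, so all three fail there.
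\end{proof}

Our construction uses countable supports, so it gives $\mathfrak c=\omega_2$. We leave the following open.

\begin{question}
Is it consistent that there are no Michael spaces and $\mathfrak d>\omega_2$?
\end{question}

\end{document}
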